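\documentclass[12pt]{article}
\usepackage{fullpage, amsmath, amssymb, amsthm, hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}

\def\Q{\mathbb{Q}}
\def\Qb{\overline{\mathbb{Q}}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\F{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\OO{\mathcal{O}}
\def\cS{\mathcal{S}}
\def\cL{\mathcal{L}}
\def\p{\mathfrak{p}}
\def\q{\mathfrak{q}}
\def\kk{\Bbbk}
\def\ba{\mathbf{a}}
\def\be{\mathbf{e}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title{Heights and zeros of coefficients of algebraic power series}
\author{Claude}
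\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Taylor coefficients $a_n$ of algebraic functions in characteristic zero. When the $a_n$ are algebraic numbers and their minimal recurrence has order $d$, we show that the height of $(a_n:\dots:a_{n+d-1})$ is at least $cn$ for some $c>0$ and every large $n$, unless this point is a rational function of $n$ on residue classes. We deduce the Skolem--Mahler--Lech theorem for every algebraic power series whose coefficients satisfy a three-term recurrence.
\end{abstract}

\tableofcontents

\section*{Introduction}

The Skolem--Mahler--Lech theorem \cite{Le53} says that, in characteristic zero, the set of indices at which the Taylor coefficients of a rational function vanish is \emph{eventually periodic}: it is the union of a finite set and finitely many arithmetic progressions. Rubel \cite{Ru83} asked whether the same holds for solutions of linear differential equations, that is, for sequences satisfying a linear recurrence with polynomial coefficients. B\'ezivin \cite{Be89} and Methfessel \cite{Me00} proved this up to a set of density zero. Bell, Burris and Yeats \cite{BBY12} proved it when the two extreme coefficients of the recurrence are nonzero constants. Wibmer \cite{Wi15} treated systems whose matrix is invertible over the polynomial ring, and related the question to the dynamical Mordell--Lang conjecture \cite{BGT16}.

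The first case beyond rational functions is that of algebraic functions; a recent instance of the question appears in \cite[\S4]{Za25}. In positive characteristic the zero sets were described by Adamczewski and Bell \cite{AB12}. In characteristic zero the obstacle is that the recurrence has singularities at rational numbers. It is then singular modulo almost every prime, and $p$-adic interpolation breaks down. Asymptotic expansions do not decide the matter either, because the coefficients may oscillate. Both difficulties occur already for three-term recurrences, for instance for the values of the Legendre polynomials, where Mangoubi and Weller Kadets \cite{MW24} obtained a subpolynomial bound for the number of zeros. Our first result answers Rubel's question for all algebraic series with a three-term recurrence.

\begin{theorem}\label{thm:sml-intro}(Theorem \ref{thm:sml})
Let $\Omega$ be a field of characteristic zero, and let $\sum a_nz^n\in \Omega[[z]]$ be algebraic over $\Omega(z)$. Suppose that
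\[
p_2(n)a_{n+2}+p_1(n)a_{n+1}+p_0(n)a_n=0
\]
for all large $n$, where $p_0,p_1,p_2$ are polynomials over $\Omega$, not all zero. Then $\{n\mid a_n=0\}$ is eventually periodic.
\end{theorem}

We deduce this from a result on heights which holds in every order. Let $\sum a_nz^n\in\Qb[[z]]$ be algebraic and not a polynomial, and let $d$ be the least order of a linear recurrence with polynomial coefficients satisfied by $a_n$ for large $n$. The point
\[
x_n=(a_n:a_{n+1}:\dots:a_{n+d-1})\in\PP^{d-1}(\Qb)
\]
is defined for large $n$. By Eisenstein's theorem its logarithmic height $h(x_n)$ is $O(n)$.

\begin{theorem}\label{thm:height-intro}(Theorem \ref{thm:height})
Exactly one of the following holds.
\begin{enumerate}
\item[(1)] There is $q\geq1$ such that, for each $j$, the point $x_{qn+j}$ is a rational function of $n$ for large $n$.
\item[(2)] There is $c>0$ such that $h(x_n)\geq cn$ for all large $n$.
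\end{enumerate}
\end{theorem}

Bell, Nguyen and Zannier \cite{BNZ20, BNZ23} obtained lower bounds for the heights of the coefficients of general D-finite series. Their bounds are logarithmic, and hold on a set of positive upper density. For the study of zeros one needs a bound on the projective height which is valid at \emph{every} large index.

The points $(n,x_n)$ form an orbit of a birational self-map $(s,x)\mapsto(s+1,A(s)x)$ of $\mathbb{A}^1\times\PP^{d-1}$. For these orbits we obtain the dynamical Mordell--Lang statement for curves.

\begin{theorem}\label{thm:dml-intro}(Corollary \ref{cor:dml})
For every curve $Z\subset\mathbb{A}^1\times\PP^{d-1}$ over $\Qb$, the set of $n$ with $(n,x_n)\in Z$ is eventually periodic. In particular, so is the set of $n$ with $a_n=\dots=a_{n+d-2}=0$.
\end{theorem}

The proof uses many primes of size comparable to $n$ instead of one fixed prime. We show that for large split primes $p$, the $p$-adic valuation of a block of consecutive coefficients near the index $\xi p$ is governed by a linear system which depends on $\xi$ but not on $p$. Passing through a singularity of the recurrence then forces $x_n$ to lie on an explicit hyperplane modulo $p$. An auxiliary function shows that a point of small height cannot satisfy all these congruences. The first step rests on Cartier descent, as in \cite[\S5]{Ka70}. The auxiliary function and the zero estimate follow the pattern of the methods of Siegel, Shidlovskii and Chudnovsky \cite{Sh89, CC85}. Related uses of congruences modulo many primes appear in the work of Perelli and Zannier \cite{PZ84}, and, for indices of the form $mp+h$ in recurrences with constant coefficients, in that of Luca, Ouaknine and Worrell \cite{LOW22}.

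We do not settle Rubel's question in general. If $d\geq3$, a single zero no longer forces $x_n$ to have small height, so for algebraic series of higher order we obtain only Theorems \ref{thm:height-intro} and \ref{thm:dml-intro}. For transcendental series we have no substitute for the first step of the proof.

The paper is organized as follows. Section 1 studies the difference module attached to an algebraic series. We recall generalities in \S1.1, put the recurrence in normal form in \S1.2, compute valuations in \S1.3, and prove two upper bounds for heights in \S1.4. The main results are in Section 2. We derive the congruences in \S2.1 and construct the auxiliary function in \S2.2. Theorem \ref{thm:height-intro} is proved in \S2.3, and Theorems \ref{thm:sml-intro} and \ref{thm:dml-intro} in \S2.4. In \S2.5 we treat Jacobi and Krawtchouk polynomials along rays.

\begin{convention}
We put $\kk=\Qb(s)$. For a place $w$ of a number field $K$, the absolute value $|\cdot|_w$ extends the usual one on $\Q$, and $d_w=[K_w:\Q_w]/[K:\Q]$. For a nonzero vector $x$ over $K$, let $\|x\|_w$ be its maximum norm and $h(x)=\sum_w d_w\log\|x\|_w$ its projective height. The height of a number $x$ is that of $(1,x)$. The letter $C$ denotes positive constants which may change from line to line.
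\end{convention}

\section{Difference modules attached to algebraic series}

\subsection{Modules of sequences}

\begin{definition}
Let $\cS$ be the ring of sequences in $\Qb$ modulo those which are eventually zero. It is a reduced $\kk$-algebra, with $s$ corresponding to the sequence $(n)_n$. The shift $\tau(b)_n=b_{n+1}$ is an automorphism of $\cS$. A \emph{module} is a finite-dimensional $\kk$-subspace $N\subset\cS$ with $\tau N\subseteq N$; then $\tau N=N$. We write $\kk[N]$ for the subalgebra of $\cS$ generated by $N$, and call $N$ \emph{connected} if $\kk[N]$ is a domain.
\end{definition}

\begin{remark}\label{rem:spanning}
If the column $v$ is a basis of a module $N\neq0$, then $\tau v=Av$ with $A$ invertible over $\kk$. Hence $v(n)\neq0$ for all large $n$. If $v'$ is any finite spanning family of $N$, each of $v,v'$ is obtained from the other by a matrix over $\kk$, so $h(v'(n))=h(v(n))+O(\log n)$.
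\end{remark}

The next lemma is standard in difference Galois theory \cite{PS97}. We include a proof.

\begin{lemma}\label{lem:connected}
Let $N$ be a module. The following are true.
\begin{enumerate}
\item[(1)] There is $q\geq1$ such that the images $N_j$ of $N$ under the maps $b\mapsto(b_{qn+j})_n$, for $0\leq j<q$, are connected modules of the same dimension.
\item[(2)] If $N$ is connected, then $\kk[N]\otimes_\kk\overline{\kk}$ is a domain.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $\kk[N]$ is reduced and noetherian, and $\tau$ permutes its minimal primes $\q_i$. Choose $q$ so that $\tau^q$ fixes them all. As $\kk[N]$ is an increasing union of modules, each $\q_i$ is generated by a finite-dimensional $\tau^q$-stable subspace. A basis $u_i$ of this subspace satisfies an invertible recurrence of step $q$. So on each class modulo $q$, the vector $u_i(n)$ vanishes for all large $n$ or for no large $n$. Since $\prod\q_i=0$, at each large $n$ some $u_i(n)$ vanishes.

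Let $\mathfrak{a}_j$ be the kernel of restriction to the class $j$. We have shown that each $\mathfrak{a}_j$ contains some $\q_i$. As $\bigcap\mathfrak{a}_j=0$, some $\mathfrak{a}_j$ is contained in $\q_1$, and therefore equals $\q_1$. Since $\tau$ permutes the $\mathfrak{a}_j$ transitively, they are all prime, and the spaces $N\cap\mathfrak{a}_j$ have the same dimension. This proves (1).

For (2), the algebraic closure of $\kk$ in the fraction field of $\kk[N]$ is a finite extension of $\kk$ to which $\tau$ extends. Its branch locus in the affine line is finite and invariant under translation by $1$, hence empty. So this extension is trivial, which gives (2).
\end{proof}

\begin{remark}\label{rem:algebraic}
Call a sequence \emph{algebraic} if its generating series is algebraic. Algebraic sequences are stable under linear combinations, shifts, multiplication by $n$, and restriction to arithmetic progressions. Every difference module over $\kk$ has a cyclic vector \cite[Appendix B]{HS99}, and a cyclic vector remains cyclic after multiplication by a nonzero polynomial. Hence a module spanned by algebraic sequences is spanned by the shifts of a single algebraic sequence.
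\end{remark}

\subsection{The recurrence and its singularities}

In the rest of \S1 we fix an algebraic series $f=\sum a_nz^n\in\Qb[[z]]$ which is not a polynomial.

Let $F$ be the Galois closure of $\Qb(z,f)$ over $\Qb(z)$, with group $G$ of order $e$, and let $X$ be its smooth projective curve. Fix an embedding of $F$ in $\Qb((z^{1/e}))$ extending the given expansion of $f$, and an embedding in $\Qb((z^{-1/e}))$. They define points $O_0,O_\infty$ of $X$ and valuations $\ord_0,\ord_\infty$ with values in $\frac1e\Z$. Let $f_1=f,f_2,\dots,f_r$ be a basis of the $\Qb$-span of the conjugates of $f$.

Put $\theta=z\,d/dz$. The $f_i$ form a basis of solutions of an operator
\[
\cL=\Lambda(z)\theta^r+\cdots=\sum_{j=0}^{\ell}z^jP_j(\theta),\qquad P_0P_\ell\neq0,
\]
with polynomial coefficients. It is regular singular at $0$ and $\infty$, with exponents in $\frac1e\Z$. Thus $P_0$ and $P_\ell$ have degree exactly $r$, and their roots lie in $\frac1e\Z$. The equation $\cL f=0$ reads
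\begin{equation}\label{eq:rec}
\sum_{j=0}^{\ell}P_j(n+\ell-j)\,a_{n+\ell-j}=0.
\end{equation}
Hence $\ell\geq1$, and the entries of $\ba(n)=(a_n,\dots,a_{n+\ell-1})^t$ span a module $N$, of dimension $d\geq1$.

Let $W$ be the Wronskian matrix whose $i$-th column is $(f_i,\theta f_i,\dots,\theta^{r-1}f_i)^t$. For $u$ in $\Qb((z^{1/e}))$ or $\Qb((z^{-1/e}))$, put $c=W^{-1}(u,\theta u,\dots,\theta^{r-1}u)^t$. Variation of constants gives
\begin{equation}\label{eq:variation}
u=\sum_i c_if_i,\qquad \theta c=W^{-1}(0,\dots,0,\Lambda^{-1}\cL u)^t.
\end{equation}

Put $\Sigma=\{0,\frac1e,\dots,\frac{e-1}{e}\}$ and $\pi(s)=\prod_{\beta\in\Sigma}(s-\beta)$.

\begin{lemma}\label{lem:normal}
The module $N$ has a basis $v$ such that $\tau v=Av$ with $A\in\GL_d(\Qb[s,1/\pi])$. Moreover $\det A$ has degree $0$, and the degrees of the entries of $A(s+j-1)\cdots A(s)$ are bounded above independently of $j\geq1$. Here the degree of a rational function is its order of pole at infinity.
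\end{lemma}

\begin{proof}
Let $E$ be the $\Qb[s]$-span of the entries of $\ba$, and write $E_{(t)}$ for its localization at $s=t$. By (\ref{eq:rec}), $(\tau E)_{(t)}=E_{(t)}$ outside a finite subset of $\frac1e\Z$. For $t\in\frac1e\Z$ and $j$ large, put
\[
\widetilde E_{(t)}=(\tau^{j}E)_{(t)}\ \text{ if }t\geq1,\qquad \widetilde E_{(t)}=(\tau^{-j}E)_{(t)}\ \text{ if }t<1.
\]
For the other $t$ put $\widetilde E_{(t)}=E_{(t)}$. These lattices do not depend on the large integer $j$, and differ from $E_{(t)}$ for only finitely many $t$. So they are the localizations of a $\Qb[s]$-lattice $\widetilde E$. We have $(\tau\widetilde E)_{(t)}=\tau(\widetilde E_{(t+1)})=\widetilde E_{(t)}$ for $t\notin\Sigma$. Take for $v$ a basis of $\widetilde E$.

As $P_0$ and $P_\ell$ have maximal degree among the $P_j$, the span of $\ba$ over the local ring $\OO_\infty$ at infinity is stable under $\tau^{\pm1}$. Hence $A(s)=\Gamma(s+1)^{-1}A_\infty(s)\Gamma(s)$ with $\Gamma\in\GL_d(\kk)$ and $A_\infty\in\GL_d(\OO_\infty)$. The assertions on degrees follow.
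\end{proof}

We fix such a basis $v$, and matrices $U,U'$ over $\kk$ with $\ba=Uv$ and $v=U'\ba$.

\begin{definition}
A point $\alpha\in\Sigma$ is an \emph{essential singularity} if $A$ is not the product of a power of $s-\alpha$ and a matrix which is regular and invertible at $\alpha$.
\end{definition}

\begin{proposition}\label{prop:inessential}
Suppose that $N$ is connected, that $d\geq2$, and that there is no essential singularity. Then $h(v(n))\geq cn$ for some $c>0$ and all large $n$.
\end{proposition}

\begin{proof}
We have $A=\gamma A_0$ with $\gamma\in\kk^\times$ and $A_0\in\GL_d(\Qb[s])$. By Lemma \ref{lem:normal}, $\gamma$ has degree $0$, and the polynomial matrices $A_0(s+j-1)\cdots A_0(s)$ have bounded degree. Choose a unit $b\in\cS$ with $\tau b=\gamma b$. The shifts of the entries of $b^{-1}v$ then span a finite-dimensional $\Qb$-vector space. So $b^{-1}N$ is a submodule of a finite direct sum $\bigoplus_\lambda\kk\cdot(\lambda^n)_n$ with distinct $\lambda\in\Qb^\times$. The summands are pairwise non-isomorphic of rank one. Hence $N$ has a basis $(b_n\lambda_i^n)_n$, $1\leq i\leq d$, with distinct $\lambda_i$.

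If $\lambda_1^m=\lambda_2^m$ for some $m\geq1$, the first two basis vectors have the same $m$-th power in the domain $\kk[N]$, and are therefore proportional. This is absurd. So $h(\lambda_1,\dots,\lambda_d)>0$ by Kronecker's theorem, and we conclude by Remark \ref{rem:spanning}.
\end{proof}

\subsection{Truncations modulo primes}

Choose a finite Galois extension $K$ of $\Q$ containing the $e$-th roots of unity, over which the following are defined: the curve $X$ with its $G$-action, the $f_i$ and their two expansions, each pole of the $f_i$, each point above $0$ or $\infty$, the operator $\cL$, the matrices $A,U,U'$, and the irreducible polynomial $\Phi(z,Y)$ with $\Phi(z,f)=0$. We call a rational prime \emph{split} if it splits completely in $K$. A split prime which does not divide $e$ is congruent to $1$ modulo $e$.

For a prime $\p$ of $K$, write $p$ for its residue characteristic and $\OO_\p$ for its valuation ring. By the theorems of Eisenstein and Bertini--Noether, there is a finite set $S$ of places, containing the archimedean ones, such that for $\p\notin S$ the following hold.
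\begin{itemize}
\item The prime $p$ is unramified in $K$ and does not divide $e$.
\item The $G$-cover $z:X\to\PP^1$, the functions $f_i$, and the finite set of points named above have good reduction.
\item The operator $\cL$ has $\p$-integral coefficients, $\Lambda(0)$ is a unit, and $W\in\GL_r(\OO_\p((z^{1/e})))$.
\item The nonzero coefficients of $\Phi$ are units, and $\Phi$ is absolutely irreducible modulo $\p$.
\item We have $A\in\GL_d(\OO_\p[s,1/\pi])$.
\end{itemize}
For $\p\notin S$ put
\[
\nu_\p(n)=\min_{0\leq j<\ell}\ord_\p(a_{n+j})\geq0,\qquad T_n=\sum_{m<n}a_mz^m.
\]
The polynomial $\cL T_n=-\cL(f-T_n)$ involves only $z^n,\dots,z^{n+\ell-1}$. Its coefficients are $\p$-integral combinations of $a_n,\dots,a_{n+\ell-1}$. Hence
\begin{equation}\label{eq:truncation}
\cL T_n\equiv0\pmod{\p^{\nu_\p(n)}}.
\end{equation}

\begin{lemma}\label{lem:nu-bound}
There is a constant $C$ such that $p^{\nu_\p(n)}\leq Cn$ for all $n\geq C$ and all $\p\notin S$.
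\end{lemma}

\begin{proof}
Write $\nu=\nu_\p(n)$, and apply (\ref{eq:variation}) to $u=T_n-f$. The vector $c$ has entries in $\OO_\p((z^{1/e}))$. If $n$ exceeds the order of pole of $W^{-1}$, it involves only positive powers of $z$. By (\ref{eq:truncation}), $\theta c\equiv0$ modulo $\p^\nu$. So the coefficient of $z^{m/e}$ in $c$ is divisible by $\p$ for $0<m<p^\nu$. It follows that, modulo $\p$, the series $T_n-f$ vanishes to order at least $p^\nu/e-C$ at $z=0$. The same is then true of $\Phi(z,T_n)$.

The polynomial $\Phi(z,T_n)$ has degree at most $Cn$. It is nonzero modulo $\p$. Indeed, otherwise the reduction of $\Phi$ would be a constant multiple of $Y-T_n$. As $\Phi$ and its reduction involve the same monomials, $f$ would be a polynomial. Comparing order and degree proves the lemma.
\end{proof}

The following proposition is the main arithmetic input. Its point is that the valuation does not depend on the prime.

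\begin{proposition}\label{prop:pattern}
There are a constant $C_0$ and numbers $\nu_\xi\in\{0,1\}$, indexed by $\xi\in\frac1e\Z_{\geq0}$, with the following property. For each $\xi$, each sufficiently large split prime $p$, and each $\p\mid p$,
\[
\nu_\p(n)=\nu_\xi\qquad\text{whenever}\qquad p\xi+C_0\leq n\leq p\Big(\xi+\frac1e\Big)-C_0.
\]
\end{proposition}

\begin{proof}
Consider the following conditions on $g=(g_1,\dots,g_r)\in F^r$.
\begin{enumerate}
\item[(a)] The tensor $\sum g_i\otimes f_i$, taken over the field of constants, is $G$-invariant.
\item[(b)] At each point $O$ of $X$ not above $0$ or $\infty$, the $g_i$ are regular, and so is $\sum g_i(O)f_i$.
\item[(c)] For all $i$, we have $\ord_0(g_i-\delta_{i1})>\xi$ and $\ord_\infty(g_i)\geq-\xi$.
\end{enumerate}
By (a) the span of the $g_i$ is $G$-stable, so (b) and (c) confine the $g_i$ to a fixed Riemann--Roch space. The second part of (b) is a condition only at the poles of the $f_i$. Thus (a)--(c) form a finite system of inhomogeneous linear equations over $K$. For all but finitely many $\p$, this system is solvable if and only if the same conditions are solvable on the reduction of $X$ modulo $\p$. Put $\nu_\xi=1$ if it is solvable, and $\nu_\xi=0$ otherwise.

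For $p$ large and $n$ in the stated range, Lemma \ref{lem:nu-bound} gives $\nu_\p(n)\leq1$. So it suffices to show that $\nu_\p(n)\geq1$ if and only if (a)--(c) are solvable modulo $\p$. For the rest of the proof we work on the reduction of $X$, which is a curve over $\F_p$.

Let $\delta$ be the degree of an effective divisor bounding the poles of the $f_i$. The $f_i$ are linearly independent over $\overline{\F}_p$, and a nonzero combination of them has order between $-\delta$ and $\delta$ at each geometric point $O$. Let $g\neq0$, let $\varpi$ be a uniformizer at $O$, and write $g_i=\varpi^m(\gamma_i+\cdots)$ with constants $\gamma_i$ not all zero. Then $\varpi^{-pm}\sum g_i^pf_i-\sum\gamma_i^pf_i$ has order at least $p-\delta$. Hence, for $p>2\delta$,
\begin{equation}\label{eq:order}
\Big|\ord_O\Big(\sum_i g_i^pf_i\Big)-p\min_i\ord_O(g_i)\Big|\leq\delta.
\end{equation}
The same bound holds for $\ord_0$ and $\ord_\infty$. Since $G$ acts on the $f_i$ by matrices over $\F_p$, the tuple $(g_i)$ satisfies (a) if and only if $(g_i^p)$ does. Finally, let $O$ be a pole of some $f_i$ at which all $g_i$ are regular. Then $O$ is an $\F_p$-point, so
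\begin{equation}\label{eq:polar}
\sum_i g_i^pf_i-\sum_i g_i(O)f_i=\sum_i(g_i-g_i(O))^pf_i\quad\text{is regular at }O.
\end{equation}
Put $C_0=\delta+\ell+1$.

Suppose that $g$ satisfies (a)--(c), and put $T=\sum g_i^pf_i$. By (a), $T\in\F_p(z)$. By (b) and (\ref{eq:polar}), it has no pole outside $0$ and $\infty$. By (c) and (\ref{eq:order}), it is a polynomial of degree at most $p\xi+\delta$, and $\ord_0(T-f)\geq p(\xi+\frac1e)-\delta$. So $a_m\equiv0$ for $p\xi+\delta<m<p(\xi+\frac1e)-\delta$, and $\nu_\p(n)\geq1$.

Conversely, suppose $\nu_\p(n)\geq1$. Then $\cL T_n=0$ by (\ref{eq:truncation}). The constants of $\theta$ in the function field are the $p$-th powers, and the $f_i$ have nonzero Wronskian. Hence $T_n=\sum g_i^pf_i$ for a unique $g$. Uniqueness and the invariance of $T_n$ give (a). Since $T_n$ is a polynomial, (\ref{eq:order}) and (\ref{eq:polar}) give (b). Applying (\ref{eq:order}) to $T_n-f=\sum(g_i-\delta_{i1})^pf_i$ and to $T_n$, we get
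\[
p\ord_0(g_i-\delta_{i1})\geq n-\delta>p\xi,\qquad -p\ord_\infty(g_i)\leq n+\delta<p\Big(\xi+\frac1e\Big).
\]
As $\ord_\infty$ takes values in $\frac1e\Z$, this gives (c).
\end{proof}

\begin{remark}
For $f=(1-4z)^{-1/2}$ we have $e=2$, and the system is solvable exactly when $\xi\notin\Z$. This is the familiar rule for the divisibility of $\binom{2n}{n}$ by large primes.
\end{remark}

\subsection{Upper bounds for heights}

\begin{lemma}\label{lem:ray}
Let $T=t_0+\N$ or $T=t_0-\N$, with $t_0\in\frac1e\Z$. Let $u:T\to K^d$ satisfy $u(t+1)=A(t)u(t)$ for $|t|$ large. Then the entries of $u(t)$ have height $O(1+|t|)$.
\end{lemma}

\begin{proof}
We may discard finitely many points of $T$. Let $b(t)$ be the first entry of $U(t)u(t)$. Since $v$ is a basis of $N$, the linear relations among the shifts of $(a_n)$ and the entries of $v$ amount to identities between the matrices $A,U,U'$. Hence $b$ satisfies (\ref{eq:rec}), and $u(t)=U'(t)(b(t),\dots,b(t+\ell-1))^t$. So $\cL$ maps the Puiseux series $\sum_{t\in T}b(t)z^t$ to a finite sum of powers of $z$. By (\ref{eq:variation}) this series equals $\sum c_if_i$, where the $\theta c_i$ are algebraic.

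Consider the Puiseux series whose first $m$ coefficients have a common denominator at most $C^m$ and conjugates of modulus at most $C^m$, for some $C$ and all $m$. They form a ring, which contains the algebraic series by Eisenstein's theorem. It contains $c_i$ if it contains $\theta c_i$, because $\mathrm{lcm}(1,\dots,m)\leq C^m$. The lemma follows.
\end{proof}

The recurrence alone would give the next estimate with $J\log n$ in place of $J\log(n/J)$. We need the sharper form.

\begin{lemma}\label{lem:lipschitz}
There is a constant $C_1$ such that for $n$ large, $\sqrt n\leq J\leq n/3$ and $0\leq j\leq J$,
\[
h(v(n+j))\leq h(v(n))+C_1J\log(n/J).
\]
\end{lemma}

\begin{proof}
By Remark \ref{rem:spanning} we may replace $v$ by $\ba$. We bound $\log\|\ba(n+j)\|_w-\log\|\ba(n)\|_w$ at each place. At an archimedean place it is $O(J)$, by (\ref{eq:rec}) and the maximality of $\deg P_0$. At a prime $\p\notin S$ with $p\leq J$ it is at most $\nu_\p(n)\log p\leq\log(Cn)$, by Lemma \ref{lem:nu-bound}. There are $O(J/\log J)$ such primes, so together they contribute $O(J)$.

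Write $P_0(s+\ell)=\gamma\prod_{i=1}^r(es+m_i)$, with $m_i\in\Z$ and $\gamma$ an $S$-unit. Put
\[
\Pi_i=\prod_{m=n}^{n+J-1}(em+m_i).
\]
By (\ref{eq:rec}), at each remaining place the difference is at most $-\sum_i\log|\Pi_i|_w$, plus $O(J)$ if $w\in S$. For a fixed prime $p$ we have $\ord_p\Pi_i=O(J+\log n)$, so the finite places in $S$ contribute $O(J)$. Finally $0<\Pi_i\leq(Cn)^J$, and $\Pi_i$ is divisible by the prime-to-$e$ part of $J!$, which is at least $(J/C)^J$. So the part of $\Pi_i$ supported on the primes $p>J$ is at most $(Cn/J)^J$. Adding these contributions proves the lemma.
\end{proof}

\section{Growth of heights}

In \S2.1 and \S2.2 we keep the notation of \S1, and assume that $N$ is connected and has an essential singularity $\alpha\in\Sigma$.

\subsection{Congruences at an essential singularity}

Write
\[
A=(s-\alpha)^{m_1}A_1,\qquad A^{-1}=(s-\alpha)^{-m_2}A_2,
\]
where $A_1$ and $A_2$ are regular and nonzero at $\alpha$. Since $\alpha$ is essential, $A_1^{-1}$ has a pole there, so $m_1<m_2$.

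\begin{definition}
Put $T^+=\{\alpha+1,\alpha+2,\dots\}$ and $T^-=\{\alpha,\alpha-1,\dots\}$. Let $y^+(\alpha+1)$ be a nonzero row of $A_2(\alpha)$, and let $y^-(\alpha)$ be a nonzero row of $A_1(\alpha)$. Extend these to nonzero row vectors $y^\pm(t)$, for $t\in T^\pm$, by the rule
\[
y^\pm(t+1)A(t)=y^\pm(t)\qquad(t,\ t+1\in T^\pm).
\]
\end{definition}

Applying Lemma \ref{lem:ray} to the columns of a fundamental matrix on $T^\pm$, and inverting that matrix, we see that the entries of $y^\pm(t)$ have height $O(1+|t|)$.

\begin{proposition}\label{prop:congruence}
To each $\mu\in-\alpha+\Z$ with $\mu\geq1$ one can attach a sign $\pm$ with the following property. Let $p$ be a sufficiently large split prime, let $\p\mid p$, and let $t\in T^\pm$ satisfy $|t-\alpha|\leq p/2e$. Then $n=t+p\mu$ is an integer, and
\begin{equation}\label{eq:congruence}
|y^\pm(t)v(n)|_\p\leq p^{-1}\|v(n)\|_\p.
\end{equation}
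\end{proposition}

\begin{proof}
As $p\equiv1$ modulo $e$, the number $k=\alpha+p\mu$ is an integer, and so is $n$. For $p$ large, $\mu$ is a $\p$-adic unit. Write $v(n)=p^{\omega(n)}\bar v(n)$ with $\|\bar v(n)\|_\p=1$.

Let $t\in\alpha+\Z$ with $0<|t-\alpha|\leq p/2e$. For $\beta\in\Sigma$, the number $e(t-\beta)$ is a nonzero integer of absolute value less than $p$. Hence
\begin{equation}\label{eq:transport}
A(t),\ A(t+p\mu)\in\GL_d(\OO_\p),\qquad A(t)\equiv A(t+p\mu)\pmod\p.
\end{equation}
Fix an integer $b>C_0+1$ such that $U$ and $U'$ are regular at $\alpha\pm b$. For $p$ large, their values at $k\pm b$ are $\p$-integral, so $\omega(k\pm b)=\nu_\p(k\pm b)$. By (\ref{eq:transport}) and Proposition \ref{prop:pattern},
\[
\Delta:=\omega(k+1)-\omega(k)=\omega(k+b)-\omega(k-b)=\nu_\mu-\nu_{\mu-1/e}.
\]
Thus $\Delta$ depends only on $\mu$. The relation $v(k+1)=A(k)v(k)$ gives
\[
A_1(k)\bar v(k)=p^{\Delta-m_1}\mu^{-m_1}\bar v(k+1),\qquad A_2(k)\bar v(k+1)=p^{m_2-\Delta}\mu^{m_2}\bar v(k).
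\]
If $\Delta>m_1$, then $y^-(\alpha)\bar v(k)\equiv0$ modulo $\p$, and we attach the sign $-$ to $\mu$. Otherwise $\Delta<m_2$, so $y^+(\alpha+1)\bar v(k+1)\equiv0$, and we attach the sign $+$. In either case the congruence propagates along $T^\pm$ by (\ref{eq:transport}).
\end{proof}

\subsection{The auxiliary function}

Fix a sign, and write $T=T^\pm$ and $y=y^\pm$. Let $t_0$ be the endpoint of $T$, and let $T_H=\{t_0\pm j\mid0\leq j<H\}$.

For $D\geq0$, let $E_D\subset\cS$ be the $K[s]$-module generated by the monomials of degree $D$ in the entries of $v$. It is free, say of rank $\rho_D$. The function $D\mapsto\rho_D$ is the Hilbert function of a graded algebra generated in degree one. It is therefore a nonzero polynomial for large $D$, and
\begin{equation}\label{eq:hilbert}
\rho_{D-1}/\rho_D\longrightarrow1.
\end{equation}
If $\be_D$ is a basis of $E_D$, then $\tau\be_D=B_D\be_D$ with $B_D\in\GL_{\rho_D}(K[s,1/\pi])$.

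Write $E_{D,t}=E_D/(s-t)E_D$, and write $Q_t$ for the image of $Q\in E_D$. For $t\notin\Sigma$ the shift induces isomorphisms $E_{D,t+1}\to E_{D,t}$, given on row coordinates by $B_D(t)$. We call them \emph{transport}. They are compatible with multiplication. We regard $y(t)$ as the class of $y(t)v$ in $E_{1,t}$, so that transport carries $y(t+1)$ to $y(t)$.

Fix $D\geq1$. For $n\geq n_0$, where $n_0$ depends on $D$, evaluation at $n$ gives a linear form $Q\mapsto Q(n)$ on $E_{D,n}$, compatible with transport and with the product $E_1\times E_{D-1}\to E_D$. For $t\in T$ put
\[
I_t=y(t)E_{D-1,t}\subseteq E_{D,t}.
\]
These subspaces correspond to one another under transport.

\begin{lemma}\label{lem:dimension}
We have $\dim I_t=\rho_{D-1}$ for all $t\in T$.
\end{lemma}

\begin{proof}
The pairs $(t,y)\in\mathbb{A}^1\times\PP^{d-1}$ for which multiplication by $y$ is not injective on $E_{D-1,t}$ form a closed set. By Lemma \ref{lem:connected}(2), this set does not meet the geometric generic fiber. So its image in $\mathbb{A}^1$ is finite. As $T$ is infinite and $\dim I_t$ is constant on $T$, the lemma follows.
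\end{proof}

\begin{definition}
Let $V$ be a nonzero $\tau$-stable $K(s)$-subspace of $K(s)E_D$. Then $E(V)=V\cap E_D$ is a direct summand of $E_D$, and its fibers $E(V)_t\subseteq E_{D,t}$ correspond under transport. The \emph{slope} of $V$ is
\[
\sigma(V)=\frac{\dim\big(E(V)_t/(E(V)_t\cap I_t)\big)}{\dim V},
\]
which does not depend on $t\in T$.
\end{definition}

Only finitely many slopes occur. Fix $V'$ of minimal slope $\sigma$, and a basis $e'_1,\dots,e'_{\rho'}$ of $E(V')$. By Lemma \ref{lem:dimension},
\begin{equation}\label{eq:slope}
0\leq\sigma\leq1-\rho_{D-1}/\rho_D.
\end{equation}
From now on we assume that $\sigma<1/2$, and fix $\epsilon>0$ with $\sigma+\epsilon\leq1/2$. For an integer $H\geq2$ put $L=\lceil(\sigma+\epsilon)H\rceil$, so that $L\leq H$. In the next three lemmas the constants may depend on $D$ and $\epsilon$, but not on $H$.

\begin{lemma}\label{lem:siegel}
There is a nonzero element
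\[
Q=\sum_{i=1}^{\rho'}\sum_{k=0}^{L}q_{ik}\binom{\pm(s-t_0)}{k}e'_i\in E(V')
\]
such that $Q_t\in I_t$ for all $t\in T_H$, where the $q_{ik}$ are integers of $K$ whose conjugates have modulus at most $\exp(CH)$.
\end{lemma}

\begin{proof}
For each $t\in T_H$, the subspace $E(V')_t\cap I_t$ of $E(V')_t$ is cut out by $\sigma\rho'$ linear forms. Their coefficients are obtained from $t$, $y(t)$ and fixed constants by a bounded number of field operations, so they have height $O(H)$. The binomial coefficients take integer values between $0$ and $2^H$ on $T_H$. After clearing denominators, we have $\sigma\rho'H$ equations in more than $(\sigma+\epsilon)\rho'H$ unknowns, with integral coefficients whose conjugates have modulus at most $\exp(CH)$.

Siegel's lemma over $K$ \cite[Appendix 1]{La02} says that $m$ linear equations in $m'>m$ unknowns, with integral coefficients whose conjugates are bounded by $B\geq1$, have a nonzero integral solution whose conjugates are bounded by $C_K(C_Km'B)^{m/(m'-m)}$. Here $m/(m'-m)\leq1/\epsilon$, which gives the lemma.
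\end{proof}

We fix such a $Q$. The following zero estimate is where the minimality of $\sigma$ is used.

\begin{lemma}\label{lem:zero}
Let $n>\max(n_0,H+1)$. If $Q(n)=Q(n+1)=\dots=Q(n+J)=0$, then $J\leq\rho_D\epsilon H+C$.
\end{lemma}

\begin{proof}
Let $V\subseteq V'$ be the span of the shifts of $Q$, and let $m\leq\rho_D$ be its dimension. Then $Q,\tau Q,\dots,\tau^{m-1}Q$ is a basis of $V$. Multiplying these by fixed nonzero polynomials which clear the denominators of $B_D$ and its shifts, we obtain $Q_0,\dots,Q_{m-1}\in E(V)$. Their coordinates in $\be_D$ have degree at most $L+C$.

Let $\Delta\in K[s]$ be the determinant of $Q_0,\dots,Q_{m-1}$ in a basis of $E(V)$. It is nonzero, and it divides every coordinate of $Q_0\wedge\dots\wedge Q_{m-1}$ in $\bigwedge^mE_D$. Hence
\[
\deg\Delta\leq m(L+C).
\]

If $t,\dots,t+m-1$ lie in $T_H$, then by transport every $(Q_i)_t$ lies in $E(V)_t\cap I_t$. This subspace has codimension $\sigma(V)m\geq\sigma m$ in $E(V)_t$. So $\Delta$ vanishes at $t$ to order at least $\sigma m$.

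Next let $n\leq n'\leq n+J-m+1$. Evaluation at $n'$ kills every $Q_i$. It is nonzero on $E(V)_{n'}$. Otherwise, by transport, every element of $E(V)$ would vanish at all integers $\geq n'$, and $V$ would be zero. So $\Delta(n')=0$.

Counting zeros, we get $\sigma m(H-m)+J-m\leq m(L+C)$. Since $L\leq(\sigma+\epsilon)H+1$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:divisible}
Let $p\geq\max(2eH,C)$ be a split prime, and let $\p\mid p$. Suppose that $t\in T_H$ and the integer $n\geq n_0$ are congruent modulo $\p$ and satisfy (\ref{eq:congruence}). Then
\[
|Q(n)|_\p\leq p^{-1}\|v(n)\|_\p^D.
\]
\end{lemma}

\begin{proof}
Take $C$ so large that all the fixed data are $\p$-integral. Let $Y(t)$ be the $\rho_{D-1}\times\rho_D$ matrix of multiplication by $y(t)$. By Lemma \ref{lem:dimension}, we may assume that $Y(t_0)$ has rank $\rho_{D-1}$ modulo $\p$. Since $p\geq2eH$, the transport matrices between $t_0$ and $t$ are invertible over $\OO_\p$. So $y(t)$ and $Y(t)$ are integral, and $Y(t)$ has rank $\rho_{D-1}$ modulo $\p$.

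Since $L<p$, the coordinates of $Q$ lie in $\OO_\p[s]$. It follows that $Q_t=y(t)Q'_t$, where $Q'$ is an $\OO_\p$-linear combination of the entries of $\be_{D-1}$. Now the coordinates of $Q-(y(t)v)Q'\in E_D$ lie in $\OO_\p[s]$ and vanish at $t$. Their values at $n$ are therefore divisible by $\p$. We conclude by (\ref{eq:congruence}), since $\|\be_j(n)\|_\p\leq\|v(n)\|_\p^j$ for $j=D-1,D$.
\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{prop:essential}
Suppose that $N$ is connected and has an essential singularity. Then $h(v(n))\geq cn$ for some $c>0$ and all large $n$.
\end{proposition}

\begin{proof}
Put $\kappa=[K:\Q]$, and let $C_1$ be as in Lemma \ref{lem:lipschitz}. Using (\ref{eq:hilbert}), choose in turn $D\geq1$, $\eta\in(0,1)$ and $\epsilon>0$ such that
\[
1-\frac{\rho_{D-1}}{\rho_D}\leq\frac1{16\kappa},\qquad DC_1\eta\leq\frac1{8\kappa},\qquad \epsilon\leq\min\Big(\frac1{16\kappa},\frac{\eta}{2\rho_D}\Big).
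\]
Make the choices of \S2.2 for both signs. Let $M$ be a large integer, to be fixed at the end. In what follows $n$ is large in terms of $M$, and \emph{the constants $C$ depend on neither $M$ nor $n$}. Put
\[
H=\lfloor n/M\rfloor,\qquad J=\lfloor\eta H\rfloor.
\]

Proposition \ref{prop:congruence} attaches a sign to each $\mu\in-\alpha+\Z$ with $1\leq\mu\leq M/4e$. For one of the two signs, the set $\mathcal{M}$ of those $\mu$ which carry it satisfies
\[
\sum_{\mu\in\mathcal{M}}\frac1\mu\geq\frac12\log M-C.
\]
We work with this sign. Let $Q$ be given by Lemma \ref{lem:siegel}. By (\ref{eq:slope}) we have $L\leq H/8\kappa+1$. Since $\rho_D\epsilon\leq\eta/2$, Lemma \ref{lem:zero} provides an integer $n'\in[n,n+J]$ with $Q(n')\neq0$.

Let $\mathcal{P}$ be the set of split primes $p$ such that $n'-p\mu\in T_H$ for some $\mu\in\mathcal{M}$. Such a prime satisfies $p\geq n/2\mu\geq2eH$. In particular it determines $\mu$. For given $\mu$, the primes in question are all the split primes in an interval of length $(H-1)/\mu$ contained in $[n/2\mu,2n/\mu]$. By Chebotarev's theorem, the sum of their logarithms is $(1+o(1))H/\kappa\mu$ as $n\to\infty$ with $M$ fixed. Hence
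\begin{equation}\label{eq:primes}
\sum_{p\in\mathcal{P}}\log p\geq\frac{H}{2\kappa}\log M-CH.
\end{equation}

We now bound $\lambda_w=\log|Q(n')|_w-D\log\|v(n')\|_w$ at each place $w$. For $k\leq L$, we have
\[
\left|\binom{\pm(n'-t_0)}{k}\right|\leq\frac{(3n)^k}{k!}\leq\Big(\frac{9n}{L}\Big)^L.
\]
So at an archimedean place,
\[
\lambda_w\leq L\log(9n/L)+CH\leq\frac{H}{8\kappa}\log M+CH.
\]
Since $n'-t_0\in\frac1e\Z$, these binomial coefficients have denominators dividing $e^{2L}$. Hence $\lambda_w\leq CH$ on a fixed finite set of finite places, and $\lambda_w\leq0$ at all other finite places. If $\p$ lies above $p\in\mathcal{P}$, then $\lambda_\p\leq-\log p$, by Proposition \ref{prop:congruence} and Lemma \ref{lem:divisible}.

The product formula gives $\sum_wd_w\lambda_w=-Dh(v(n'))$. Using (\ref{eq:primes}), we obtain
\[
Dh(v(n'))\geq\frac{3H}{8\kappa}\log M-CH.
\]
On the other hand, Lemma \ref{lem:lipschitz} and the choice of $\eta$ give
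\[
Dh(v(n'))\leq Dh(v(n))+\frac{H}{8\kappa}\log M+CH.
\]
Therefore
\[
Dh(v(n))\geq\Big(\frac{\log M}{4\kappa}-C\Big)H.
\]
Fix $M$ so that the factor in parentheses is at least $1$. Then $h(v(n))\geq\lfloor n/M\rfloor/D$ for all large $n$.
\end{proof}

\begin{theorem}\label{thm:height}
Let $\sum a_nz^n\in\Qb[[z]]$ be algebraic and not a polynomial. Let $d$ be the least order of a linear recurrence with polynomial coefficients satisfied by $a_n$ for large $n$, and put $x_n=(a_n:\dots:a_{n+d-1})$. Exactly one of the following holds.
\begin{enumerate}
\item[(1)] There are $q\geq1$ and $R_0,\dots,R_{q-1}\in\PP^{d-1}(\kk)$ such that $x_{qn+j}=R_j(n)$ for all $j$ and all large $n$.
\item[(2)] There is $c>0$ such that $h(x_n)\geq cn$ for all large $n$.
\end{enumerate}
\end{theorem}

\begin{proof}
In case (1) we have $h(x_n)=O(\log n)$, so the two cases exclude each other. The coordinates of $x_n$ form a basis of a module. Let $q$ and $N_0,\dots,N_{q-1}$ be given by Lemma \ref{lem:connected}(1) for this module. The coordinates of $x_{qn+j}$ span $N_j$. If the common dimension of the $N_j$ is $1$, then (1) holds.

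Suppose that it is at least $2$. By Remark \ref{rem:algebraic}, each $N_j$ is the module attached as in \S1.2 to an algebraic series which is not a polynomial. It is connected, so either Proposition \ref{prop:inessential} or Proposition \ref{prop:essential} applies to it. By Remark \ref{rem:spanning}, there is $c_j>0$ with $h(x_{qn+j})\geq c_jn$ for all large $n$. This gives (2).
\end{proof}

\subsection{Zero sets}

\begin{corollary}\label{cor:dml}
In the situation of Theorem \ref{thm:height}, let $Z\subset\mathbb{A}^1\times\PP^{d-1}$ be a curve over $\Qb$. Then the set of $n$ with $(n,x_n)\in Z$ is eventually periodic. In case (2) it is finite.
\end{corollary}

\begin{proof}
We may assume that $Z$ is irreducible and dominates $\mathbb{A}^1$. Then every point $(n,x)\in Z$ satisfies $h(x)=O(\log n)$, which settles case (2). In case (1), each of the curves $n\mapsto(qn+j,R_j(n))$ either meets $Z$ in finitely many points, or lies in $Z$ up to finitely many points.
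\end{proof}

Taking $Z=\mathbb{A}^1\times\{(0:\dots:0:1)\}$ gives the last assertion of Theorem \ref{thm:dml-intro}. For $d=2$ this proves the next theorem over $\Qb$. The general case follows by specialization.

\begin{theorem}\label{thm:sml}
Let $\Omega$ be a field of characteristic zero, and let $f=\sum a_nz^n\in\Omega[[z]]$ be algebraic over $\Omega(z)$. Suppose that $p_2(n)a_{n+2}+p_1(n)a_{n+1}+p_0(n)a_n=0$ for all large $n$, where $p_0,p_1,p_2\in\Omega[s]$ are not all zero. Then $\{n\mid a_n=0\}$ is eventually periodic.
\end{theorem}

\begin{proof}
If $f$ is a polynomial or $p_0p_2=0$, the set is finite or cofinite. So assume that neither is the case. Then $(a_n,a_{n+1})\neq(0,0)$ for large $n$. Put
\[
M_1=\begin{pmatrix}0&p_2\\-p_0&-p_1\end{pmatrix},\qquad M_q(s)=M_1(s+q-1)\cdots M_1(s),
\]
and let $\Delta_q\in\Omega[s]$ be the upper right entry of $M_q$. For large $n$, the vector $(a_{n+q},a_{n+q+1})^t$ is a nonzero multiple of $M_q(n)(a_n,a_{n+1})^t$. If $\Delta_q=0$ for some $q\geq1$, the zero set therefore has eventual period $q$. Conversely, if $a_n$ vanishes on an infinite progression of difference $q$, then $\Delta_q=0$. It remains to derive a contradiction from the assumption that all the $\Delta_q$ are nonzero and the zero set is infinite.

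We first bound the period over a number field. Suppose that the $p_i$ have coefficients in a number field $K$, that $p_0p_2\neq0$, and that $q$ is minimal with $\Delta_q=0$. We claim that Euler's function satisfies $\varphi(q)\leq2[K:\Q]$. We may assume $q\geq3$. The map $l(s)\mapsto l(s+1)M_1(s)$ on row vectors induces a bijection of $\PP^1(K(s))$. The orbit $l_0,\dots,l_{q-1}$ of $(1:0)$ has exactly $q$ elements. This bijection acts on cross-ratios by $s\mapsto s+1$. So the cross-ratios of the $l_i$ have period $q$, hence lie in $K$, and are invariant under cyclic permutation of the indices. In the coordinate which sends $l_0,l_1,l_2$ to $\infty,0,1$, the $l_i$ are thus points of $\PP^1(K)$ permuted cyclically by an element of $\mathrm{PGL}_2(K)$. This element has order $q$. Hence $K$ contains $\zeta+\zeta^{-1}$ for a primitive $q$-th root of unity $\zeta$, which proves the claim.

Now let $\Phi(z,Y)$ be the irreducible polynomial of $f$. It is absolutely irreducible, because $\Omega((z))$ is a regular extension of $\Omega$. By Eisenstein's theorem, the $a_n$ and the coefficients of $\Phi$ and of the $p_i$ lie in a finitely generated $\Q$-subalgebra $\mathcal{A}$ of $\Omega$. By Noether normalization, there is $\kappa$ such that every nonzero element of $\mathcal{A}$ has nonzero image under some homomorphism to a number field of degree at most $\kappa$. Choose $q_0$ such that $\varphi(q)>2\kappa$ for $q>q_0$. By the Bertini--Noether theorem, we may choose such a homomorphism under which $p_0p_2\Delta_1\cdots\Delta_{q_0}$ stays nonzero, and $\Phi$ stays absolutely irreducible and keeps all its monomials.

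The specialized series is algebraic, is not a polynomial, and has infinitely many zero coefficients. Its coefficients satisfy a recurrence of order $2$ and none of smaller order. By Corollary \ref{cor:dml}, they vanish on an infinite progression. So some specialized $\Delta_q$ is zero. By the claim, the least such $q$ is at most $q_0$. This contradicts the choice of the homomorphism.
\end{proof}

\subsection{An example}

We end with a classical family of sequences to which Theorem \ref{thm:sml} applies.

\begin{example}
Let $\lambda_1,\lambda_2$ be distinct nonzero complex numbers. Let $k\geq1$, $k_0\geq0$ and $b_1,b_2$ be integers, and let $\beta_1,\beta_2\in\Q$. Define $c_n$ to be the coefficient of $t^{kn+k_0}$ in
\[
(1-\lambda_1t)^{b_1n+\beta_1}(1-\lambda_2t)^{b_2n+\beta_2}.
\]
Put $\phi=\prod_i(1-\lambda_it)^{b_i/k}$ and $\psi=\phi^{-k_0}\prod_i(1-\lambda_it)^{\beta_i}$. Let $u(z)$ be the power series with $u=z\phi(u)$. By Lagrange inversion,
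\[
\sum_{m\geq0}z^m\,[t^m]\big(\psi\phi^m\big)=\frac{\psi(u)}{1-z\phi'(u)}.
\]
This series is algebraic, and $c_n$ is its coefficient of index $kn+k_0$. So the sequence $(c_n)$ is algebraic.

Moreover, $c_n$ is the residue at $0$ of $R^n\omega$, where
\[
R=t^{-k}\phi^k,\qquad \omega=t^{-k_0-1}\prod_i(1-\lambda_it)^{\beta_i}\,dt.
\]
Over $\mathbb{C}(s)$, the corresponding twisted de Rham cohomology of $\PP^1\setminus\{0,\lambda_1^{-1},\lambda_2^{-1},\infty\}$ has dimension $2$. So the classes of $R^s\omega$, $R^{s+1}\omega$ and $R^{s+2}\omega$ are linearly dependent; this is a contiguity relation of Gauss. Hence $(c_n)$ satisfies a three-term recurrence, and $\{n\mid c_n=0\}$ is eventually periodic.

The Jacobi polynomials and the binary Krawtchouk polynomials are given by
\[
P_m^{(a,b)}(x)=[t^m]\Big(1+\frac{x+1}{2}t\Big)^{m+a}\Big(1+\frac{x-1}{2}t\Big)^{m+b},\qquad
K_m(j;l)=[t^m](1-t)^j(1+t)^{l-j}.
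\]
Fix a complex number $x\neq\pm1$, and let $(m,a,b)$ run through an arithmetic progression in $\N\times\Q^2$ with integral difference and $m\to\infty$. Then the set of its terms at which $P_m^{(a,b)}(x)=0$ is eventually periodic. Likewise, the integral zeros of Krawtchouk polynomials, studied in \cite{KL96}, form an eventually periodic subset of every arithmetic progression of triples $(m,j,l)\in\N^3$ with $m\to\infty$. Infinite zero sets do occur: $K_m(j;2j)=0$ for all odd $m$.
\end{example}

\end{document}
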